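\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathbf B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\up}[1]{\lceil #1\rceil}
\newcommand{\down}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Complements on threefolds]{Boundedness of complements for threefolds in mixed characteristic and in characteristic five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Shokurov's conjecture on the boundedness of complements for excellent klt threefold singularities with standard coefficients and algebraically closed residue field of characteristic $p>3$. For $p>5$ we also prove it for log Fano contractions with positive-dimensional base.
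\end{abstract}
\maketitle

\section{Introduction}
A basic way to study a klt singularity or a Fano variety is to choose a mildly singular anti-pluricanonical divisor on it. Shokurov called such divisors complements and conjectured that they exist in a degree which depends only on the dimension. In characteristic zero this was proved by Shokurov for surfaces \cite{Sho00}, by Prokhorov and Shokurov for germs of threefolds \cite{PS01}, and by Birkar in general \cite{Bir19}.

These proofs lift complements from a divisor by Kawamata--Viehweg vanishing, and much less is known where that theorem fails. Hacon and Witaszek constructed bounded complements of pl-flipping contractions of threefolds in characteristic $p>2$ \cite{HW22}, and Xie and Xue carried their construction over to mixed characteristic \cite{XX22}. For projective threefolds of Fano type over a field, the conjecture is known when $p$ is sufficiently large, by work of Liu \cite{Liu26} and Jiang \cite{Jia25,Jia26}. We know of no earlier bound for general klt threefold singularities in mixed characteristic or in characteristic five. In the latter case vanishing fails on log del Pezzo surfaces, and even terminal threefolds need not be Cohen--Macaulay \cite{ABL22,Tot24}.

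This article treats both cases. Let $\Lambda$ denote an excellent local domain with a dualising complex whose residue field $k$ is algebraically closed of characteristic $p>0$. Its fraction field may have characteristic $0$ or $p$. An \emph{$n$-complement} of a pair $(X,B)$ is a log canonical pair $(X,B^c)$ with $B^c\geq B$ and $n(K_X+B^c)\sim0$.

\begin{theorem}\label{main}
There is a positive integer $n$, independent of $\Lambda$ and $p$, with the following property. Let $X=\Spec\Lambda$ and let $(X,B)$ be a three-dimensional klt pair with standard coefficients. If $p>3$, then $(X,B)$ has an $n$-complement for which the closed point is a log canonical centre.
\end{theorem}

Neither $\Q$-factoriality nor a lower bound on discrepancies is assumed. As usual, complements bound indices.

\begin{corollary}\label{cor}
Let $(X,B)$ and $n$ be as in Theorem \ref{main}. Let $T$ be a reduced $\Q$-Cartier divisor such that $(X,T+B)$ is log canonical and the closed point is a log canonical centre. Then $n(K_X+T+B)\sim0$.
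\end{corollary}

For $p>5$ we also treat flipping and divisorial contractions, conic bundles, and degenerations of log del Pezzo surfaces.

\begin{theorem}\label{relative}
Let $X\to Z=\Spec\Lambda$ be a projective contraction with $\dim X=3$ and $\dim Z>0$. Let $(X,B)$ be a klt pair with standard coefficients such that $-(K_X+B)$ is nef and big over $Z$. If $p>5$, then $(X,B)$ has an $n$-complement, with $n$ as in Theorem \ref{main}.
\end{theorem}

The next result takes the place of the Cohen--Macaulay property in characteristic five. The term $B$-integral is defined in Section \ref{prelim}; it applies to every Weil divisor.

\begin{theorem}\label{index}
Let $Y=\Spec\Lambda$ with $p>3$, and let $(Y,S+B)$ be a three-dimensional plt pair with standard coefficients, where $S$ is a $\Q$-Cartier prime divisor of characteristic $p$. If $D$ is a $\Q$-Cartier $B$-integral divisor with $D|_S\sim0$, then $5D\sim0$.
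\end{theorem}

The factor five is necessary, and it produces indices which do not occur in characteristic zero (Subsection \ref{example}). We do not treat $p\leq3$, non-standard coefficients, or Theorem \ref{relative} for $p=5$.

\subsection{The idea of the proof of Theorem \ref{main}}
Following \cite{PS01}, we take a plt blow-up $Y\to X$. Its exceptional divisor is a log del Pezzo pair $(S,B_S)$, and we must lift a complement from $S$ to $Y$. Hacon and Witaszek observed that vanishing is unnecessary if the complement is a Frobenius stable section \cite[Section 4]{HW22}. We use this technique in the form provided by the $+$-stable sections of \cite{BMP23}, as in \cite{XX22}.

When $S$ is projective, there may be no stable complement of bounded index. The model case is $(\mathbb P^2,(1-\frac1m)C)$, with $C$ a supersingular cubic and $m\gg0$. In Proposition \ref{surface} we show that whenever this happens, a birational model of $S$ carries a Calabi--Yau boundary whose reduced part $C$ supports an ample divisor. Sections of positive degree on $C$ are stable. From this we deduce a vanishing theorem for test modules on $S$, which says that a complement lifts to $Y$ as soon as it lifts locally.

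Local lifting can fail only when $p=5$, at points of type $(2,3,5)$. Theorem \ref{index} shows that the fifth power of the complement lifts there. To prove that theorem, we extract a log canonical place of a local $6$-complement; compare \cite[Section 6]{HW22}. If the new exceptional surface again has a point at which lifting may fail, we change the complement and obtain a deeper place. The depth is bounded, so eventually no such point remains, and the theorem reduces to a Frobenius computation on a surface.

\section{Preliminaries}\label{prelim}
From now on $p>3$. The ambient schemes of our pairs are normal, integral, and projective over a ring $\Lambda$ as above; $\Lambda=k$ is allowed. Divisors have rational coefficients. We use \cite{Kol13} for singularities of pairs, \cite{Tan18} for the MMP, relative vanishing and connectedness on surfaces, and \cite[Section 2]{BMP23} and \cite{KW21} for Bertini theorems and log resolutions in dimension three. Strict transforms are indicated by subscripts, or not at all.

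We put $\OO(D)=\OO(\down D)$ and write $D\sim D'$ if $D-D'$ is principal. The divisor of a section $s$ of $\OO(D)$ is $\operatorname{div}(s)+D$, and $s$ \emph{vanishes} at the points of its support.

Let $B$ have standard coefficients $1-\frac1m$, where $m\in\mathbb Z_{>0}\cup\{\infty\}$. A divisor $D$ is \emph{$B$-integral} if its coefficient along every prime divisor with $m<\infty$ lies in $\frac1m\mathbb Z$. If $\down B=0$, such a divisor satisfies $\up{D-B}=\down D$.

Let $(T,S+B)$ be plt with standard coefficients and $\down B=0$, and put $A=-(K_T+S+B)$. The different $B_S$ on the normalisation $S^\nu$ has standard coefficients. A $\Q$-Cartier $B$-integral divisor $D$ restricts to a $B_S$-integral divisor $D|_S$, defined up to linear equivalence \cite[3.35--3.45]{Kol13}. Hence
\begin{equation}\label{round}
K_T+S+\up{D+A}=\down D,\qquad K_{S^\nu}+\up{(D+A)|_S}=\down{D|_S}.
\end{equation}
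If $T$ is a surface, then formally at a point of $S$ we have $B=(1-\frac1m)L$ for a curve $L$ such that $(T,S+L)$ is lc and $K_T+S+L$ is Cartier. The different there is $1-\frac1{rm}$, where $r$ is the Cartier index of $L$.

A boundary on $\mathbb P^1$ has \emph{type} $(m_1,m_2,\ldots)$ if its non-zero coefficients are $1-\frac1{m_i}$.

\subsection{Plt blow-ups}
\begin{theorem}[{\cite[Theorems 2 and 9]{Kol21}}]\label{dlt}
Let $(Y,\Delta)$ be a three-dimensional pair with $\Delta$ a boundary. There is a projective birational morphism $\pi\colon Y'\to Y$ with reduced exceptional divisor $E$ such that $(Y',E+\Delta_{Y'})$ is dlt and $K_{Y'}+E+\Delta_{Y'}$ is $\pi$-nef. The components of $E$ are $\Q$-Cartier and $E$ supports a $\pi$-ample divisor. In particular, $E$ is the whole exceptional locus.
\end{theorem}

We record two standard consequences.

\begin{lemma}\label{blowup}
Let $(Y,B)$ be a local klt threefold pair. There is a projective birational morphism $Y_1\to Y$ whose exceptional locus is a prime divisor $E$, such that $-E$ is ample and $(Y_1,E+B_1)$ is plt. We may require either that $E$ lies over the closed point, or that $E$ is an lc place of a given non-klt lc pair $(Y,B+\Theta)$ with $\Theta\geq0$ and $\down{B+\Theta}=0$.
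\end{lemma}
\begin{proof}
On a log resolution choose an anti-ample exceptional divisor $F$ with general coefficients. Let $H$ be the image in $Y$ of a general effective divisor $\Q$-linearly equivalent to $-F$. In the second case, take the lc threshold of $H$ with respect to $B+(1-\delta)\Theta$ for small $\delta>0$. In the first case, include in $F$ a large multiple of the divisor of the maximal ideal, and take the threshold with respect to $B$. The resulting pair has a unique lc place, which is of the required kind. Apply Theorem \ref{dlt}.
\end{proof}

\begin{lemma}[Inversion of adjunction]\label{inversion}
Let $(Y,S+\Delta)$ be a threefold pair with $S$ prime and $\Q$-Cartier and $\Delta\geq0$. If $(S^\nu,\Delta_S)$ is klt, then $(Y,S+\Delta)$ is plt near $S$.
\end{lemma}
\begin{proof}
Localise at a closed point of $S$. Each component of $\Delta$ meets $S$ in a curve, so $\down\Delta=0$ by the surface case. Apply Theorem \ref{dlt}. If $E\neq0$, it meets the strict transform of $S$ in a curve. By the negativity lemma, this curve has log discrepancy at most zero for $(S^\nu,\Delta_S)$, a contradiction. Thus $E=0$ and the pair is plt.
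\end{proof}

Taking limits, if $(Y,S+B)$ is plt, $\Theta\geq0$ is $\Q$-Cartier, and $(S^\nu,B_S+\Theta|_S)$ is lc, then $(Y,S+B+\Theta)$ is lc near $S$.

\subsection{Stable sections}
Suppose that $\Lambda$ is complete. For a $\Q$-Cartier divisor $N$ on $T$, let
\[
\BB(T,N)=\bigcap_{f\colon T'\to T}\operatorname{Tr}_f H^0(T',K_{T'}+\up{f^*N})\subseteq H^0(T,K_T+\up N),
\]
where $f$ runs over normal alterations. This is the space $\BB^0(T,\{-N\};K_T+\up N)$ of \cite[Section 4]{BMP23}. By definition it is unchanged by birational pull-back, increases with $N$, and is preserved by traces of finite covers. It is all of $H^0$ if $(T,\{-N\})$ is globally F-regular \cite[Section 6]{BMP23}.

\begin{theorem}[{\cite[Theorem 7.2]{BMP23}}]\label{lift}
Let $S\subset T$ be a $\Q$-Cartier prime divisor, where $\dim T\leq3$. Let $N$ be big and semiample, with integral coefficient along $S$. Then every element of $\BB(S^\nu,N|_S)$ lifts to a section of $K_T+S+\up N$ which lies in $\BB(T,N+\delta S)$ for all $\delta>0$.
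\end{theorem}

To obtain this form, apply the cited theorem on a log resolution, with the boundary $S+\{-N\}$ and the Cartier divisor $K_T+S+\up N$. The lifts belong to the adjoint space $\BB^0_S$, which is contained in $\BB^0$ once the coefficient of $S$ is lowered \cite[Section 4]{BMP23}.

If $T$ is a surface of characteristic $p$, we write $\tau(N)\subseteq\OO(K_T+\up N)$ for the test module $\tau(\omega_T,-N)$. It is coherent, and it equals $\OO(K_T+\up N)$ wherever $(T,\{-N\})$ is snc. By \cite{BST15}, its completion at a closed point $y$ is $\BB(\Spec\widehat\OO_{T,y},N)$, and $\BB(T,N)\subseteq H^0(T,\tau(N))$.

\begin{lemma}\label{curves}
Let $(C,B)$ be a projective klt curve over $k$ with standard coefficients and $\deg(K_C+B)\leq0$. Let $N$ be $B$-integral of positive degree. Then $\BB(C,N)=H^0(C,K_C+\up N)$, unless $p=5$, the boundary has type $(2,3,5)$, and $\deg N=\frac1{30}$.
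\end{lemma}
\begin{proof}
Suppose that $\deg(K_C+B)<0$. We have $\{-N\}\leq B$, and $(C,B)$ is globally F-regular unless $p=5$ and its type is $(2,3,5)$ \cite[Theorem 4.2]{Wat91}. Consider that case, with marked points $P_1,P_2,P_3$. If $\{-N\}\neq B$, then $\{-N\}$ is supported at two points or is bounded by a boundary of type $(2,2,5)$ or $(2,3,4)$, and we are done. If $\{-N\}=B$, apply this to $N-\frac12P_1$ and $N-\frac13P_2$. It follows that $\BB(C,N)$ contains $H^0(K_C+\up N-P_i)$ for $i=1,2$. These subspaces span when $\deg N>\frac1{30}$.

Suppose that $\deg(K_C+B)=0$. The index one cover is an elliptic curve, its degree is prime to $p$, and $N$ becomes integral on it. The trace is surjective on sections, so we may assume that $C$ is elliptic. Every section of $N$ comes from a subsheaf of degree one, so we may also assume that $\deg N=1$. By duality, we must show that the non-split extension
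\[
0\to\OO_C\to\mathcal E\to\OO_C(N)\to0
\]
splits on no finite cover. The bundle $\mathcal E$ is stable, and on an elliptic curve semistability is preserved by all finite pull-backs (see \cite{Oda71} for Frobenius). A split pull-back would be unstable.
\end{proof}

\subsection{Surface lemmas}
Let $(S,B)$ be a klt surface pair of characteristic $p$ with standard coefficients, and put $A=-(K_S+B)$. We call a closed point $y$ \emph{bad} if $\tau(A)_y\neq\OO_{S,y}$, that is, if $(S,B)$ is not strongly F-regular at $y$. That there are no bad points for $p>5$ is well known \cite[Theorem 3.1]{HX15}.

\begin{lemma}\label{local}
Work locally at a closed point $y\in S$, and let $D$ be $B$-integral.
\begin{enumerate}
\item We have $\tau(D+A)=\OO(D)$ unless $y$ is bad and $D\sim0$. In that case $\tau(D+A)$ consists of the sections vanishing at $y$.
\item If $y$ is bad, then $p=5$ and there is a plt blow-up $g\colon V\to S$ whose exceptional curve $\Gamma$ has different of type $(2,3,5)$. If $\Theta\geq0$ and $\Gamma$ has non-negative log discrepancy for $(S,B+\Theta)$, then all other divisors have positive log discrepancy.
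\item If $y$ is bad and $T\geq0$ is $B$-integral and passes through $y$, then $(S,B+\frac16T)$ is not klt. There is such a $T\sim6A$ for which this pair is lc.
\end{enumerate}
\end{lemma}
\begin{proof}
We may complete at $y$. Take a plt blow-up $g\colon V\to S$ with exceptional curve $\Gamma$ of log discrepancy $a$. Then $A_V=-(K_V+\Gamma+B_V)=g^*A-a\Gamma$ is ample. Consider the numbers $t\geq0$ for which $D_t=g^*D-t\Gamma$ has integral coefficient along $\Gamma$. The modules $F_t=H^0(V,D_t)$ filter $\OO(D)$ and have zero intersection. Apply Theorem \ref{lift} and Lemma \ref{curves} to $D_t+A_V$. By \eqref{round}, we get
\[
F_t\subseteq\tau(D+A)+F_{t+1},
\]
unless $t=0$, $p=5$, and $\Gamma$ has type $(2,3,5)$. By Chevalley's lemma, $\tau(D+A)$ contains every section vanishing at $y$, and it equals $\OO(D)$ outside this exceptional case. A non-vanishing section exists only if $D\sim0$. This proves (1) and the first assertion of (2).

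Let $y$ be bad, so that $A_V\cdot\Gamma=\frac1{30}$. The log discrepancy of $\Gamma$ for $B+\Theta$ is non-negative exactly when $\Theta_V\cdot\Gamma\leq\frac1{30}$. As $\frac45+\frac1{30}<1$, the pair $(V,\Gamma+B_V+\Theta_V)$ is then plt. This proves (2).

In (3), the divisor $T_V|_\Gamma$ is non-zero, effective and $B_\Gamma$-integral, so its degree is at least $\frac15$. This gives the first claim. For the second, $\down{6A_V|_\Gamma}$ has degree zero, and its section lifts to $V$ by Theorem \ref{lift} and Lemma \ref{curves} applied to $7A_V$.
\end{proof}

\begin{corollary}\label{restriction}
Let $(Y,S+B)$ be a plt threefold pair with standard coefficients, where $\down B=0$ and $S$ is a $\Q$-Cartier prime divisor of characteristic $p$. Put $A=-(K_Y+S+B)$. For a $\Q$-Cartier $B$-integral divisor $D$, put $\cQ_D=\OO(D)/\OO(D-S)$.
\begin{enumerate}
\item $S$ is normal and $\tau((D+A)|_S)\subseteq\cQ_D\subseteq\OO_S(D|_S)$.
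\item If $y\in S$ is not bad and $D|_S\sim0$ near $y$, then $D\sim0$ near $y$.
\item Suppose that $-S$ is ample and $H^1(S,\tau((D-jS+A)|_S))=0$ for all $j\geq1$. Then $H^0(Y,D)\to H^0(S,\cQ_D)$ is surjective.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), complete $Y$ at a closed point of $S$. The punctured spectrum of $S$ is regular, and it is connected by Grothendieck's connectedness theorem. Hence $S^\nu$ is local. Theorem \ref{lift} gives the inclusions on $S^\nu$. For $D=0$, Lemma \ref{local} shows that $\OO_S$ contains the maximal ideal of $\OO_{S^\nu}$. The residue fields agree, so $S$ is normal.

For (2), lift a non-vanishing section by (1). In (3), we have $H^1(\cQ_{D-jS})=0$ for $j\geq1$, because the inclusions in (1) have finite colength. Serre vanishing and descending induction on $j$ give $H^1(Y,D-S)=0$.
\end{proof}

\section{Vanishing on surfaces}
The following proposition is used for both Theorem \ref{main} and Theorem \ref{index}. The surface in it may have bad points.

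\begin{proposition}\label{vanishing}
Let $(W,C+B)$ be a projective dlt surface pair over $k$ with standard coefficients and $\down{C+B}=C$. Assume that $-(K_W+C+B)$ is nef and that $C$ is the support of an effective ample divisor $G$. Let $N$ be ample and $(C+B)$-integral. If $C$ is irreducible with different of type $(2,3,5)$, assume that $N\cdot C>\frac1{30}$. Then
\[
H^1(W,\tau(N))=H^1(W,K_W+\up N)=0.
\]
\end{proposition}
\begin{proof}
It suffices to treat $\tau(N)$, which has finite colength. By Lemma \ref{local}(2), no point of $C$ is bad for $(1-\frac1m)C+B$, whatever $m$ is. Hence $\tau(N')=\OO(K_W+\up{N'})$ near $C$ for every $(C+B)$-integral divisor $N'$.

By Serre vanishing, there is $t_0>0$ such that $t_0G$ is Cartier and $H^1(\tau(N+t_0G))=0$. Subtracting from $N$ small general multiples of the components of $C$ changes neither $\tau(N)$ nor $\tau(N+t_0G)$. We may therefore assume that, for $0\leq t\leq t_0$, the coefficients of $N+tG$ along $C$ become integral one at a time.

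Suppose that this happens for $N'=N+tG$ and a component $\Gamma$. For small $\delta>0$, \eqref{round} gives an exact sequence
\[
0\to\tau(N')\to\tau(N'+\delta G)\to\OO_\Gamma(K_\Gamma+\up{N'|_\Gamma}).
\]
For sufficiently divisible $m$, the divisor $N'|_\Gamma$ is integral for the different of $(1-\frac1m)(C-\Gamma)+B$, and Lemma \ref{curves} applies to it. By Theorem \ref{lift}, the last arrow is surjective on global sections. Thus $H^1(\tau(N'))$ injects into $H^1(\tau(N'+\delta G))$. Composing these maps embeds $H^1(\tau(N))$ in $H^1(\tau(N+t_0G))=0$.
\end{proof}

\section{Complements on surfaces}
Let $(S,B)$ be a projective klt surface pair over $k$ with standard coefficients such that $A=-(K_S+B)$ is ample. By \eqref{round}, $\BB(S,(n+1)A)\subseteq H^0(S,nA)$. A section of $nA$ with divisor $T$ \emph{defines a complement} if $(S,B+\frac1nT)$ is lc.

\begin{proposition}\label{surface}
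There is an integer $n_0$, independent of $(S,B)$ and $k$, such that one of the following holds.
\begin{enumerate}
\item For some $1\leq n\leq n_0$, an element of $\BB(S,(n+1)A)$ defines a complement.
\item A section of $12A$ defines a complement, and $H^1(S,\tau(D+A))=0$ for every $B$-integral divisor $D\equiv cA$ with $c>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1.} Suppose that $(S,B+\Delta)$ is not lc for some effective $\Delta\equiv A$. Here we argue as in \cite[Sections 2 and 4]{HW22}. By tie-breaking, there is $\Theta\geq0$ such that $A-\Theta$ is ample and $(S,B+\Theta)$ is lc with a unique lc place $C$. Let $g\colon V\to S$ extract $C$, or be the identity if $C\subset S$. Write
\[
K_V+C+B_V+\Theta_V=g^*(K_S+B+\Theta),\qquad P=-(K_V+C+B_V),
\]
where $B_V$ and $\Theta_V$ do not contain $C$. For small $\delta>0$, the divisor $P-(1-\delta)\Theta_V$ is ample. So $P\sim_\Q H+(1-\delta)\Theta_V$ with $H$ general and ample, and adding this divisor to $C+B_V$ gives a plt Calabi--Yau pair.

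Run a $P$-MMP $h\colon V\to W$. It does not contract $C$, the pair $(W,C+B_W)$ is plt, $P_W$ is big and semiample, and $P_W\cdot C>0$. The log Fano curve $(C,B_C)$ has an $n$-complement with $n\leq6$. By Lemma \ref{curves} and Theorem \ref{lift}, it lifts to
\[
s\in\BB(V,(n+1)h^*P_W+\delta C)\subseteq\BB(S,(n+1)A).
\]
The inclusion holds because $h^*P_W\leq P=g^*A-aC$ with $a>0$. Let $T$ be the divisor of $s$ as a section of $nP_W$. For $t<1$, the pair $(W,C+B_W+\frac tnT)$ is plt near $C$, and so everywhere by connectedness \cite[Theorem 5.2]{Tan18}. It is therefore lc for $t=1$. The pair defined by $s$ on $S$ is crepant to it, and (1) holds.

From now on we assume that
\begin{equation}\label{we}
(S,B+\Delta)\text{ is lc for every effective }\Delta\equiv A.
\end{equation}
Then every non-zero section of $nA$ defines a complement.

\emph{Step 2.} Let $\epsilon$ be the constant of Lemma \ref{acc} below, and suppose that $(S,B)$ is $\epsilon$-lc. Its coefficients then lie in a finite set. By Alexeev's theorem \cite{Ale94}, in the form \cite[Lemma 3.1]{CTW17}, the divisor $L=rA$ is Cartier for an integer $r$ depending only on $\epsilon$. Riemann--Roch gives $|L|\neq\emptyset$. Let $\Gamma$ be a component of a member. As $\deg 2L|_\Gamma\geq2$, Theorem \ref{lift} applied to a point of $\Gamma^\nu$ shows that $\BB(\Gamma^\nu,2L)\neq0$. A second application gives $\BB(S,3L)\neq0$. Thus (1) holds with $n=3r-1$.

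\emph{Step 3.} Otherwise, extract a divisor of log discrepancy less than $\epsilon$ and apply Lemma \ref{acc}. This gives an effective $\Delta\equiv A$ such that $(S,B+\Delta)$ is not klt. We choose $\Delta$ with infinitely many lc places if this is possible. Take a dlt modification $g\colon V\to S$ and write
\[
K_V+C+B_V+E=g^*(K_S+B+\Delta).
\]
Here $C$ is the reduced part, while $B_V$ and $E$ are the remaining parts of the strict transforms of $B$ and $\Delta$. The surface $V$ is of Fano type. We have
\[
P:=-(K_V+C+B_V)=g^*A-G\equiv E,
\]
where $G$ is effective with support $C$.

Run a $P$-MMP $h\colon V\to W$. It contracts only components of $E$, so it is an isomorphism near the nodes of $C$. Hence $(W,C+B_W)$ is dlt, and $P_W$ is semiample. If $P_W\equiv0$, then (2) holds by Lemma \ref{trivial} below.

\emph{Step 4.} Suppose that $P_W\not\equiv0$. For every effective $\Theta\equiv P_W$, the pair $(W,C+B_W+\Theta)$ is crepant to a pair as in \eqref{we}, and so it is lc. Therefore every lc centre of $(W,C+B_W)$ dominates the image of the morphism defined by $P_W$. That image is thus a curve, $C$ is horizontal, and $C$ has no nodes. By our choice of $\Delta$, no pair in \eqref{we} has infinitely many lc places.

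Write $P_W\equiv\lambda F$, where $F\simeq\mathbb P^1$ is a general fibre, and let $C_1$ be a component of $C$. We claim that the different on $C_1$ has coefficients at most $1-\epsilon$. If not, there is a divisor $C'$ of log discrepancy less than $\epsilon$ which meets $C_1$ on a log resolution. Extract $C'$ if it is not on $W$; the resulting surface is of Fano type. Lemma \ref{acc} applied to $C+C'$ gives a $\Theta$ as above for which $C_1$ and $C'$ are lc places. Since they meet, there are infinitely many lc places, a contradiction.

The classification of log Fano curves with standard coefficients now gives $P_W\cdot C_1\geq\epsilon$. As $C_1\cdot F\leq2$, we get $\lambda\geq\epsilon/2$. Fix an even integer $n\geq2/\epsilon$. For small $\delta>0$, the divisor
\[
N=\delta g^*A+(n+1-\delta)h^*P_W-F
\]
on $V$ is big and semiample, and $N+F\leq(n+1)g^*A$. The boundary $(C+B_V)|_F$ has type $(\infty,\infty)$ or $(2,2,\infty)$, since $p\neq2$. Hence $N|_F\sim((n+1)P+\delta G)|_F$ is integral for a boundary of type $(m,m)$ or $(2,2,m)$, and $K_F+\up{N|_F}\sim nP|_F\sim0$. Lemma \ref{curves} and Theorem \ref{lift} give $\BB(S,(n+1)A)\neq0$. So (1) holds.
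\end{proof}

It remains to prove the two lemmas. The first is a familiar use of the ascending chain condition; see \cite{CTW17} for similar arguments.

\begin{lemma}\label{acc}
There is a rational number $0<\epsilon<\frac1{30}$, independent of $k$, with the following property. Let $V$ be a surface of Fano type and $C+B$ a boundary with standard coefficients, where $C$ is reduced. Suppose that $(V,\Xi)$ is lc, $K_V+\Xi\equiv0$, and $\Xi\geq(1-\epsilon)C+B$. Then $-(K_V+C+B)$ is $\Q$-linearly equivalent to an effective divisor.
\end{lemma}
\begin{proof}
Otherwise a $-(K_V+C+B)$-MMP ends with a Mori fibre space $V'$ on which $K_{V'}+C+B$ is relatively ample. The pair $(V',\Xi)$ is lc. For small $\epsilon$, so is $(V',C+B)$, by the ACC for lc thresholds on surfaces. Moreover, $C$ is relatively ample, and $K_{V'}+tC+B$ is relatively trivial for some $t\in[1-\epsilon,1)$. For small $\epsilon$ this contradicts the ACC for horizontal coefficients of relatively trivial lc pairs of dimension at most two \cite[Lemma 2.3]{CTW17}. Both ACC statements are uniform in $k$; the first follows from the second by adjunction to a curve.
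\end{proof}

\begin{lemma}\label{trivial}
In Step 3 above, suppose that $P_W\equiv0$. Then $12(K_S+B+\Delta)\sim0$, and $H^1(S,\tau(D+A))=0$ for every $B$-integral divisor $D\equiv cA$ with $c>0$.
\end{lemma}
\begin{proof}
The morphism $h$ contracts exactly $\Supp E$. Subtracting a small $g$-exceptional divisor from $g^*\Delta=G+E$ gives an effective ample divisor with support $C\cup\Supp E$. This support is therefore connected, and $C\subset W$ supports an effective ample divisor $G'$. In particular $S\setminus\Supp\Delta=W\setminus C$, and Proposition \ref{vanishing} applies to $(W,C+B_W)$.

Put $L=-12(K_W+C+B_W)\equiv0$. By adjunction, each component of $C$ is elliptic or has different of type
\[
(2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6),\ (2,2,\infty)\text{ or }(\infty,\infty).
\]
Hence $L$ is Cartier near $C$. If $C$ is a chain of rational curves, then $L|_C$ is trivial by degree. Otherwise $C$ is an elliptic curve or a cycle, and $\OO_C(L)=\omega_C^{-12}$ is trivial again. The group $H^1(W,L-C)$ is dual to $H^1(W,K_W+\up{-L+\delta G'})$, which vanishes by Proposition \ref{vanishing}. So $L$ has a section and $L\sim0$. This gives the first assertion.

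Next we claim that every bad point $y\in\Supp\Delta$ is the image of a component of $C$. If $(S,B+\Delta)$ is not klt at $y$, this follows from Lemma \ref{local}(2). Otherwise $g$ is an isomorphism over $y$, and $y\in\Supp E$. The point $h(y)$ lies on $C$ and is not a node. Formally at $h(y)$, enlarge $C+B_W$ to a reduced lc boundary whose log canonical divisor is Cartier, as in Section \ref{prelim}. Its crepant pull-back to $V$ is integral and at least $B_V+E$. It thus has a reduced component through $y$, contradicting Lemma \ref{local}(2).

Now put $M=D-(K_S+B+\Delta)-c\Delta\equiv0$. Then $g^*M=h^*M_W$ for a $(C+B_W)$-integral divisor $M_W$. For $0<\delta\ll\eta\ll1$, consider the nef and big divisors
\[
N_0=h^*(M_W+\delta G'),\qquad N_1=g^*(M+c\Delta)+\eta\,g_*^{-1}\Delta.
\]
Let $\mu\colon U\to S$ factor through $V$, be an isomorphism off $\Supp\Delta$, and be a log resolution of all these divisors near $\Xi=\mu^{-1}(\Supp\Delta)$. Pull $N_0$ and $N_1$ back to $U$. Subtracting very small effective divisors supported on $\Xi$, we make both ample without changing their round-ups or test modules. The difference $N_1-N_0$ is effective with support $\Xi$.

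Relative Kawamata--Viehweg vanishing for $U\to W$ and Proposition \ref{vanishing} give
\[
H^1(U,\tau(N_0))=H^1(W,\tau(M_W+\delta G'))=0.
\]
We pass from $N_0$ to $N_1$ by adding one curve at a time, as in Ramanujam's vanishing theorem \cite{Ram72}. After a general perturbation as above, the coefficients of $N_t=(1-t)N_0+tN_1$ along $\Xi$ become integral one at a time. When this happens along $\Gamma$, the test module grows by $\OO_\Gamma(K_\Gamma+\up{N_t}|_\Gamma)$. This sheaf has no $H^1$, since $N_t$ is ample. Hence $H^1(U,\tau(N_1))=0$, and so $H^1(S,\mathcal K)=0$ for $\mathcal K=\mu_*\tau(N_1)$.

We have $\up{D-B-(1-\eta)\Delta}=\down D$, so $\mathcal K$ has finite colength in $\OO(D)$. Off $\Supp\Delta$ it equals $\tau(D+A)$. Let $y\in\Supp\Delta$ be a bad point near which $D\sim0$. By the claim, some component $\Gamma$ of $C$ lies over $y$. The coefficient of $K_U+\up{N_1}$ along $\Gamma$ is $\ord_\Gamma D-1$, so the sections of $\mathcal K$ vanish at $y$. Lemma \ref{local}(1) now shows that $\mathcal K\subseteq\tau(D+A)$ everywhere. The quotient has finite length, and the vanishing follows.
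\end{proof}

\section{Cartier indices along plt centres}
In this section we bound the local obstruction to lifting.

\begin{proof}[Proof of Theorem \ref{index}]
We may assume that $Y$ is complete, $D|_S=0$, and $D\not\sim0$. By Corollary \ref{restriction}(2), the closed point $y$ is bad. So $p=5$. Let $\Gamma\subset V\to S$ be as in Lemma \ref{local}, and put $A=-(K_Y+S+B)$.

Call an effective divisor $T\sim6A$ \emph{admissible} if it does not contain $S$ and $(S,B_S+\frac16T|_S)$ is lc but not klt. Then $\Gamma$ is the only lc place of this pair. Admissible divisors exist by Lemma \ref{local} and Corollary \ref{restriction}(1). For such a $T$, put $\Delta_T=S+B+\frac16T$. By adjunction and its inversion, $(Y,\Delta_T)$ is lc and not plt, $\down{\Delta_T}=S$, and no lc centre is a curve in $S$. Every lc place $v\neq\ord_S$ has $v(T)>0$. Define
\[
\theta(T)=\min\{v(S)/v(T)\mid v\neq\ord_S\text{ is an lc place of }(Y,\Delta_T)\}.
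\]
The minimum is attained on a log resolution.

\emph{Step 1: the extraction.} Fix $T$ and put $\theta=\theta(T)$. For small $\delta>0$, the pair $(Y,\Delta_T-\delta(S-\theta T))$ is lc, and its lc places are those attaining the minimum. Extract one of them by Lemma \ref{blowup}, obtaining $\pi\colon Y_1\to Y$ with exceptional divisor $E$. With $A_1=-(K_{Y_1}+S_1+E+B_1)$, we have
\[
T_1\sim6A_1,\qquad S_1\equiv\theta T_1,
\]
and $A_1$ is ample.

The pair $(Y_1,S_1+B_1)$ is plt, so $S_1$ is normal. Every component of the curve $S_1\cap E$ is an lc place of $(S,B_S+\frac16T|_S)$. Hence $S_1=V$, $S_1\cap E=\Gamma$, and $A_1\cdot\Gamma=\frac1{30}$. By Lemma \ref{local}(2), there are no bad points on $S_1$.

Put $P=\pi^*D=D_1+eE$. Let $1-\frac1r$ be the coefficient of $\Gamma$ in the different of $B_1$ on $S_1$. Then $E|_{S_1}=\frac1r\Gamma$, and the coefficient of $\Gamma$ in $D_1|_{S_1}$ lies in $\frac1r\mathbb Z$. As $P|_{S_1}=0$, the number $e$ is an integer. Thus $P$ is $B_1$-integral, and it is Cartier near $S_1$ by Corollary \ref{restriction}(2).

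\emph{Step 2: $\theta(T)$ is bounded away from zero.} Let $Y^\circ=Y\setminus\{y\}$. The module $H^1(Y^\circ,D-S)=H^2_y(\OO(D-S))$ has finite length, because $\OO(D-S)$ is Cohen--Macaulay on $Y^\circ$. Choose $\ell>0$ such that $\ell S$ is principal and its equation kills this module. Then
\[
H^1(Y^\circ,D-(\ell+1)S)\to H^1(Y^\circ,D-S)
\]
is zero. If the section $1$ of $\OO_S(D|_S)$ lifted to $\OO(D)/\OO(D-(\ell+1)S)$ on $Y^\circ$, it would therefore lift to $\OO(D)$. That would give $D\sim0$.

On $Y_1$ we have $\OO(P-jS_1)/\OO(P-(j+1)S_1)=\OO_V(-jS_1|_V)$, and
\[
\down{-jS_1|_V}=K_V+\up{(A_1-jS_1)|_V+\delta\Gamma}
\]
for small $\delta>0$. If $6j\theta<1$, then $(A_1-jS_1)\cdot\Gamma>0$, and this sheaf has no $H^1$ by relative vanishing for $V\to S$. Were this true for all $j\leq\ell$, we would obtain the forbidden lift. So
\begin{equation}\label{depth}
\theta(T)\geq\frac1{6\ell}\quad\text{for every admissible }T.
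\end{equation}

\emph{Step 3: the surface $E$.} Since $\theta>0$, the centre of $E$ is $y$. Thus $E$ is a projective surface over $k$, normal by Corollary \ref{restriction}. Write $(1-\frac1m)\Gamma+B_E$ for the different of $B_1$ on $E$. Then $S_1|_E=\frac1m\Gamma$, so $\Gamma$ is ample on $E$. Adjunction to $\Gamma$ through $E$ agrees with adjunction through $S_1$. Hence $(E,\Gamma+B_E)$ is plt, its different on $\Gamma$ has type $(2,3,5)$, and its bad points lie off $\Gamma$. We have two lifting statements.
\begin{enumerate}
\item[(a)] Let $L\equiv c\Gamma$ be $B_E$-integral, with $c>0$. Every section of $L|_\Gamma$ lifts to a section of $\tau(L+A_1|_E+\frac1m\Gamma)\subseteq\OO_E(L)$. Such a lift vanishes at all bad points.
\item[(b)] For $D'=T_1$ and for $D'=5P$, every section of $\OO(D')/\OO(D'-E)$ lifts to $Y_1$.
\end{enumerate}
Statement (a) follows from Theorem \ref{lift} and Lemmas \ref{curves} and \ref{local}(1), as $(L+A_1)\cdot\Gamma>\frac1{30}$. Statement (b) follows from Corollary \ref{restriction}(3) and Proposition \ref{vanishing}, applied to the divisors $(D'-jE+A_1)|_E+\frac1m\Gamma$.

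\emph{Step 4: removing the bad points.} Suppose that $E$ has a bad point $z$. We claim that $1/\theta$ is an integer and that $\theta(T')<\theta$ for some admissible $T'$.

First let $T'$ be any admissible divisor such that $E$ is an lc place of $\Delta_{T'}$ and $z\in\Supp T'_1$. By Lemma \ref{local}(3) and adjunction, $\Delta_{T'}$ has an lc place $v\neq\ord_E$ whose centre on $Y_1$ contains $z$. This centre lies in $T_1'$ and not in $S_1$. Thus
\[
v(S)=\ord_E(S)\,v(E),\qquad v(T')>\ord_E(T')\,v(E).
\]
As $\ord_E(T')=\ord_E(T)$, we get $\theta(T')<\theta$. Taking $T'=T$ shows that $z\notin\Supp T_1$.

Put $L=T_1|_E$. Among its sections which do not vanish at $z$, take one with the largest order $b$ along $\Gamma$. Then $L-b\Gamma\equiv c\Gamma$ with $c\geq0$. If $c>0$, subtracting a section given by (a) increases $b$. So $c=0$ and $1/\theta=mb$ is an integer.

By (a), the section defining $L$ has the same restriction to $\Gamma$ as a section of the test module, which vanishes at $z$. Lift the latter to $Y_1$ using Corollary \ref{restriction}(1) and (b). Its divisor $T_1'\sim6A_1$ passes through $z$ and does not contain $\Gamma$. By Lemma \ref{local}(2), $T'=\pi_*T_1'$ is admissible, and $E$ is an lc place of $\Delta_{T'}$. This proves the claim.

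By \eqref{depth}, the integer $1/\theta$ can increase only finitely many times. We may therefore choose $T$ so that $E$ has no bad points.

\emph{Step 5: conclusion.} The divisor $P|_E$ is numerically trivial and Cartier near $\Gamma\simeq\mathbb P^1$. Lift a generator of $\OO_\Gamma(P)$ locally to $E$. As $E$ has characteristic five, the fifth powers of these lifts glue to a section of $\OO_E(5P)/\OO_E(5P-5\Gamma)$. The group $H^1(E,5P-5\Gamma)$ is dual to $H^1(E,K_E+\up{5\Gamma-5P})$. This vanishes by Proposition \ref{vanishing}, because $\Gamma^2\in\frac1{30}\mathbb Z$ and so $5\Gamma^2>\frac1{30}$.

Hence $5P|_E$ has a non-zero section, which vanishes nowhere. As $E$ has no bad points, it lifts to $Y_1$ by Corollary \ref{restriction}(1) and (b). The divisor of the lift is disjoint from $E=\pi^{-1}(y)$, so it is zero. Thus $5D\sim0$.
\end{proof}

\section{Boundedness of complements}
We can now prove the main results. Let $n$ be the least common multiple of $60$ and $1,\ldots,n_0$.

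\begin{proof}[Proof of Theorem \ref{main}]
Let $Y\to X$ be given by Lemma \ref{blowup}, with exceptional divisor $S$ over the closed point. Then $A=-(K_Y+S+B_Y)\equiv-aS$ for some $a>0$, and Proposition \ref{surface} applies to $(S,B_S)$.

It suffices to lift to $Y$ a section of $mA|_S$ defining a complement, for some $m$ dividing $n$. Indeed, if $T$ is the divisor of the lift, then $(Y,S+B_Y+\frac1mT)$ is lc by inversion of adjunction. Its push-forward to $X$ is an $m$-complement with lc place $S$. The image of the restriction map to $S$ is unchanged by completing $\Lambda$, so we may assume that $\Lambda$ is complete.

In case (1) of Proposition \ref{surface}, the section lifts by Theorem \ref{lift} applied to $(m+1)A$.

In case (2), let $s\in H^0(S,12A|_S)$ define a complement. We claim that $s^5\in H^0(S,\cQ_{60A})$. At points where $s$ vanishes, this follows from Lemma \ref{local}(1) and Corollary \ref{restriction}(1). At any other point, $12A|_S$ is locally trivial. By Theorem \ref{index}, so is $60A$, and hence $\cQ_{60A}=\OO_S(60A|_S)$ there. Finally, $(60A-jS)|_S$ is numerically a positive multiple of $A|_S$ for all $j\geq1$. So $s^5$ lifts by Corollary \ref{restriction}(3).
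\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $m>n$, the pair $(X,(1-\frac1m)T+B)$ is klt. An $n$-complement $B^c$ of it satisfies $B^c\geq T+B$, because $nB^c$ is integral. The difference is $\Q$-Cartier and cannot pass through an lc centre of $(X,T+B)$. So $B^c=T+B$.
\end{proof}

\subsection{The proof of Theorem \ref{relative}}
For $p>5$ we may use the threefold MMP over $Z$ \cite[Section 9]{BMP23} and the following two results.
\begin{itemize}
\item If $S$ is a surface of del Pezzo type over $k$, $N$ is nef and big, and $(S,\{-N\})$ is klt, then $H^1(S,K_S+\up N)=0$ \cite[Theorem 1.1]{ABL22}.
\item If $(Y,\{-N\})$ is a $\Q$-factorial klt threefold pair and $\mu\colon\tilde Y\to Y$ is a log resolution, then $R\mu_*\OO(K_{\tilde Y}+\up{\mu^*N})=\OO(K_Y+\up N)$ \cite[Theorem 3]{BK23}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{relative}]
We may assume that $X$ is $\Q$-factorial. By tie-breaking with the maximal ideal of $\Lambda$, there is $\Theta\geq0$ such that $-(K_X+B+\Theta)$ is ample and $(X,B+\Theta)$ is lc with a unique lc place $S$, which lies over the closed point. Extract $S$ if necessary and run an MMP for $A=-(K+S+B)$, as in Step 1 of Proposition \ref{surface}. We obtain a $\Q$-factorial model $Y$ of Fano type over $Z$ on which $A$ is nef. On it $A\sim_\Q\Theta'$, where $(Y,S+B+\Theta')$ is lc with unique lc place $S$, and $\Theta'$ contains the transform of a general ample divisor. It suffices to find an $n$-complement of $(Y,S+B)$.

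The divisor $-S$ is $\Q$-linearly equivalent to an effective divisor not containing $S$. Run a $(-S)$-MMP with scaling of $A$, say $Y=Y_0\dashrightarrow\cdots\dashrightarrow Y_r$. It does not contract $S$. On $Y_r$ the divisor $-S$ is nef, so $S$ is the support of the closed fibre. Put $N_\lambda=(n+1)A-\lambda S$. There are numbers
\[
0=\lambda_0\leq\cdots\leq\lambda_r<\lambda_{r+1}=\infty
\]
such that $N_\lambda$ is nef on $Y_i$ for $\lambda_i\leq\lambda\leq\lambda_{i+1}$, and the step $Y_{i-1}\dashrightarrow Y_i$ is $N_{\lambda_i}$-trivial. The existence of $\Theta'$ shows that every $(Y_i,S+B)$ is plt, that $S\subset Y_i$ is of del Pezzo type, and that $N_\lambda|_S$ is big.

For $\lambda_i\leq\lambda\leq\lambda_{i+1}$, put
\[
H(\lambda)=H^1(Y_i,K_{Y_i}+\up{N_\lambda})=H^1(Y_i,nA-(\down\lambda+1)S).
\]
By \cite{BK23}, this does not depend on the choice of $i$. There are no bad points, so Corollary \ref{restriction} gives exact sequences
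\[
0\to\OO(nA-(j+1)S)\to\OO(nA-jS)\to\OO_S(K_S+\up{N_j|_S})\to0.
\]
By \cite{ABL22}, the maps $H(\lambda')\to H(\lambda)$ are therefore surjective for $\lambda'\geq\lambda$. On $Y_r$, the theorem on formal functions now gives $H(\lambda_r)=0$. Hence $H(0)=0$, and every section of $nA|_S$ lifts to $Y$.

Proposition \ref{surface}, applied to the ample model of $A|_S$, gives an $n$-complement of $(S,B_S)$. Lift it, and let $T$ be the divisor of the lift. All the pairs $(Y_i,S+B+\frac1nT)$ are crepant to each other, as are their restrictions to $S$. The last one is lc by inversion of adjunction, because there $S$ is the whole closed fibre. So the first one is lc too.
\end{proof}

\subsection{An example}\label{example}
In characteristic zero, an lc singularity of coregularity zero with reduced boundary has index at most two \cite{FMM22}. We show that this fails in residue characteristic five, using the wild quotient studied by Totaro \cite{Tot24}.

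Let $R=W(k)$, and let $R'$ be its extension of degree five inside $R[\zeta_{25}]$. It has Galois group $G=\mathbb Z/5$, a uniformiser $t$, and different $(t^8)$. Let $G$ act on $M=\overline M_{0,5}$ by permuting the markings cyclically. The pentagon $\Pi=\sum D_{i,i+1}$ is anticanonical, with an invariant equation $f$. Let $\tilde X$ be the germ at the vertex of $\{f=5\}$ in the anticanonical cone over $M_{R'}$. Put $X=\tilde X/G$, and let $T$ be the image of $\{t=0\}$.

Blow up $\tilde X$ with weight one on $t$ and weight five on $H^0(-K_M)$, and let $Y\to X$ be the quotient. Its exceptional divisor $S$ has normalisation $M_k/G$. The group has a single fixed point on $M_k$, namely $(0,1,2,3,4)\notin\Pi$. So $M_k/G$ is a Gorenstein del Pezzo surface. It is unirational, hence Du Val by \cite{HiW81}. The differents of $(Y,S)$ and $(Y,S+T)$ are $\frac45\Pi/G$ and $\Pi/G$, and $S$ has log discrepancy one over $X$. By inversion of adjunction, $X$ is klt and $(X,T)$ is lc. The node of $\Pi/G$ shows that its coregularity is zero.

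The sheaf $\omega_{\tilde X/R'}$ has an invariant generator, so $m(K_X+T)$ pulls back equivariantly to $t^{-9m}\OO_{\tilde X}$. The five conjugates of $t$ define an equivariant $R'$-point of $M$ reducing to the fixed point, and hence an equivariant $R'$-point of $\tilde X$. If $m(K_X+T)\sim0$, evaluating an invariant generator at this point gives an element of $\operatorname{Frac}R$ of $t$-adic valuation $-9m$. Thus $5$ divides $m$.

In particular, the section of $12A|_S$ defining the complement $\Pi/G$ is lifted by $T$ only after taking a fifth power. The same evaluation shows that $S$ is not Cartier at the image of the fixed point, although $S|_S\sim0$ there. So the factor five in Theorem \ref{index} cannot be removed.

\end{document}
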